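\documentclass[reqno,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\Hi}{\mathcal H}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The Fefferman--Stein theorem for contraction semigroups]{Approximate cancellation and the Fefferman--Stein theorem for positive contraction semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a molecular theory of $H^1$ for an arbitrary strongly continuous semigroup of positive contractions on $L^1$. We prove that the maximal function and the Littlewood--Paley function of its Poisson semigroup define the same Hardy space, with absolute constants and with no hypothesis of geometry, symmetry or curvature. Consequences include $H^1$--BMO duality, an optimal endpoint theorem for holomorphic multipliers, and a reverse Littlewood--Paley--Stein inequality which is uniform as $p\to1$.
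\end{abstract}

\maketitle

\section{Introduction}

The Hardy space $H^1(\R^n)$ can be described by a maximal function, by a square function, by singular integrals, by atoms, or as a predual of BMO \cite{FS,CW}. For martingales, the equivalence of the first two descriptions is a theorem of Davis \cite{Davis}. When $1<p<\infty$, Stein \cite{Stein} showed that much of the corresponding $L^p$ theory needs only a symmetric Markov semigroup $e^{-tL}$ on a measure space. Let $P_t=e^{-t\sqrt L}$ be its Poisson semigroup, let $f_\infty=\lim_{t\to\infty}P_tf$, and put
\begin{equation}\label{MG}
\M f=\sup_{t>0}|P_tf|,\qquad \G f=\Big(\int_0^\infty|t\partial_tP_tf|^2\,\frac{dt}t\Big)^{1/2}.
\end{equation}
Then $\|\M(f-f_\infty)\|_p$ and $\|\G f\|_p$ are both comparable to $\|f-f_\infty\|_p$, with constants depending only on $p$.

Whether there is an $H^1$ theory in the same generality has remained an open problem. On doubling metric measure spaces, under Gaussian-type bounds for the semigroup, there is such a theory; see \cite{DuongYan,HLMMY}, \cite{SongYan} for the radial maximal function, and \cite{LinZhu} for a recent local version. Without doubling, the results depend on the particular space. For the Gauss measure, the atomic space of Mauceri and Meda has a maximal characterization in dimension one \cite{MMS}, and Portal \cite{Portal} compared truncated conical maximal and square functions. On Damek--Ricci spaces, the heat and Poisson maximal functions define different Hardy spaces \cite{MMVV}.

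Approaches based on the semigroup alone go back to probabilistic work such as that of Varopoulos \cite{Var}. The results closest to ours are due to Mei \cite{Mei1,Mei2}, who defines $H^1$ by a square function of conical type and pairs it with a semigroup BMO space (see also \cite{JM}). His full duality theorems require further hypotheses, such as the curvature condition $\Gamma_2\ge0$ and an $L^{1/2}$ estimate for the semigroup. The condition $\Gamma_2\ge0$ is also assumed in the $H^\infty$ calculus on BMO of Ferguson, Mei and Simanek \cite{FMS}. For general semigroups, Xu \cite{Xu} proved $\|f-f_\infty\|_p\le C(p-1)^{-1/2}\|\G f\|_p$ for $1<p\le2$, and left open the true behavior of this inequality at the endpoint $p=1$. To our knowledge, neither of $\|\M(f-f_\infty)\|_1$ and $\|\G f\|_1$ was known to control the other in Stein's setting.

Our definition of molecules follows an idea of Dafni, Lau, Picon and Vasconcelos \cite{DLPV}, who extended earlier work of Dafni and Yue \cite{DafniYue}; see \cite{Lau} for a recent development. In the local space $h^1(\R^n)$, an atom or molecule $m$ at scale $r$ need not have integral zero. It is enough that
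\begin{equation}\label{logcond}
\Big|\int m\Big|\,\log\Big(1+\frac1r\Big)\le C.
\end{equation}
We read this as saying that exact cancellation may be replaced by an error which is integrable over the scales against $dt/t$. Accordingly, our molecules are only asked to satisfy $\int_r^\infty\|P_tm\|_1\,dt/t\le1$, a condition that reduces to \eqref{logcond} for $L=I-\Delta$. An error of a similar form appears for the truncated maximal function $S_t=\sup_{\tau\ge t}|P_\tau f|$. The running maximum of a martingale is fixed by the corresponding conditional expectation. The analogous identity $P_tS_t=S_t$ is false, but its error always satisfies
\[
\int_0^\infty\|S_t-P_tS_t\|_1\,\frac{dt}t\le 2\|\M f\|_1 .
\]
This approximate invariance takes the place of doubling, covering lemmas and kernel bounds.

With these tools we solve the problem. For every strongly continuous semigroup of positive contractions on $L^1$, symmetric or not, we prove that
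\[
C^{-1}\|\M f\|_1\le\|f\|_1+\|\G f\|_1\le C\|\M f\|_1,\qquad f\in L^1,
\]
where $C$ is an absolute constant. The resulting Hardy space has atomic and molecular decompositions, and its dual is the semigroup BMO space. It is also the largest space that the bounded holomorphic functions of $L$, on a sector wider than a half-plane, map uniformly into $L^1$. For sub-Markovian semigroups we remove the factor $(p-1)^{-1/2}$ from Xu's inequality. These results apply to the heat semigroup of any Riemannian manifold or graph. They hold with dimension-free constants on $\R^n$, on Gauss space and on the discrete cube. We do not treat the noncommutative setting, which is included in \cite{Mei1,Mei2,JM,FMS}.

Several other ingredients are borrowed. Dividing by a truncated maximal or square function is a martingale technique \cite{Garsia,Burk}. Mei \cite{Mei1} adapted it to square functions of semigroups, using the monotonicity of $P_t/t$. Cancellation of the form $(I-P_r)h$ comes from \cite{DuongYan,BZ}, and our construction of molecules is modeled on tent spaces \cite{CMS}. A subharmonicity property of heat and Poisson maximal functions was used for another purpose in \cite{CS}.

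Section~\ref{s2} fixes the notation and collects elementary estimates. Atoms, molecules and approximately invariant majorants are introduced in Section~\ref{s3}. The main theorem is proved in Section~\ref{s4}, and Section~\ref{s5} contains the applications.

\section{Notation and definitions}\label{s2}

Throughout, $(X,\mu)$ is a $\sigma$-finite measure space and $T_u=e^{-uL}$, $u\ge0$, is a strongly continuous semigroup of positive contractions on the complex space $L^1=L^1(X,\mu)$. We write $A\lesssim B$ if $A\le CB$ with an \emph{absolute} constant $C$, and $A\approx B$ if $A\lesssim B\lesssim A$. Any other dependence is shown by a subscript. We agree that $0/0=0$ and $c/0=\infty$ for $c>0$. A positive operator $P$ on $L^1$ satisfies $|Ph|\le P|h|$ and the Cauchy--Schwarz inequality
\begin{equation}\label{CS}
|Ph|^2\le P\big(|h|^2/w\big)\,Pw\qquad\text{if } w\ge0 \text{ and } w,\ |h|^2/w\in L^1.
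\end{equation}

\subsection{Functions of the generator}

For $\rho\in L^1(0,\infty)$, let $\widehat\rho$ be its Laplace transform and set
\[
T[\rho]=\int_0^\infty\rho(u)T_u\,du,\qquad \rho_t(u)=t^{-2}\rho(u/t^2).
\]
Then $\|T[\rho]\|\le\|\rho\|_1$ and $T[\rho]T[\rho']=T[\rho*\rho']$. Strong continuity of the semigroup and continuity of translations in $L^1(\R)$ give, for each $u>0$,
\begin{equation}\label{limits}
T[\rho_t]\to\Big(\int\rho\Big)I\ \text{ strongly as }t\to0,\qquad \|(I-T_u)T[\rho_t]\|\to0\ \text{ as }t\to\infty.
\end{equation}
We use the four kernels
\[
\eta(u)=\frac{e^{-1/(4u)}}{\sqrt{4\pi}\,u^{3/2}},\quad \kappa(u)=\Big(\frac1{2u}-1\Big)\eta(u),\quad k(u)=(2+u)^{-3/2},\quad \psi(u)=(1-u)e^{-u}.
\]
Here $\widehat\eta(z)=e^{-\sqrt z}$, $\widehat\kappa(z)=\sqrt z e^{-\sqrt z}$ and $\widehat\psi(z)=z(1+z)^{-2}$. The corresponding operators are
\[
P_t=T[\eta_t],\qquad Q_t=T[\kappa_t]=-t\partial_tP_t,\qquad K_t=T[k_t],\qquad \Psi_t=T[\psi_t].
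\]
The Poisson semigroup $(P_t)$ again consists of positive contractions. We always take a jointly measurable version of $T_uf(x)$. Since $\int k(u)|T_uf(x)|\,du<\infty$ almost everywhere, $P_tf(x)$ is then smooth in $t>0$ for almost every $x$. Thus \eqref{MG} makes sense, and suprema in $t$ may be taken over the rationals.

\begin{lemma}\label{kernels}
Let $0\le h\in L^1$ and $r,t,\tau,u>0$. Then:
\begin{itemize}
\item[(a)] $P_\tau h\le(\tau/t)P_th$ if $\tau\ge t$;
\item[(b)] $|\kappa_t|+\kappa_t^2/\eta_t\lesssim\eta_{t/2}$;
\item[(c)] $T_uK_rh\le e^{u/r^2}K_rh$, \ $P_rh\lesssim K_rh\approx K_{2r}h$, \ and \ $P_{2r}h\lesssim K_rP_rh\lesssim P_rh$;
\item[(d)] $\|P_\tau(I-P_t)\|\lesssim t/\tau$ and $\|P_\tau\Psi_t\|\lesssim t^2/\tau^2$, as operators on $L^1$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) are read off from $\eta_t(u)=(4\pi)^{-1/2}tu^{-3/2}e^{-t^2/(4u)}$.

The first two claims in (c) follow from $|(\log k)'|\le1$ and $\eta\lesssim k\approx k_2$. By scaling, the third follows from $\eta_2\lesssim k*\eta\lesssim\eta$. For $u\ge1/6$, these three functions are comparable to $u^{-3/2}$. On $(0,1/6]$ the function $\eta$ increases and $k\approx1$, so that
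\[
\eta_2(u)\lesssim u\,\eta(u/2)\lesssim (k*\eta)(u)\lesssim\eta(u).
\]

For (d), use $P_\tau-P_{\tau+t}=\int_\tau^{\tau+t}Q_y\,dy/y$ and $P_\tau\Psi_t=t^2(I+t^2L)^{-2}\partial_\tau^2P_\tau$, together with $\|\partial^2_\tau\eta_\tau\|_1\approx\tau^{-2}$.
\end{proof}

We also need Calder\'on's formula. Suppose that $|\rho|\le Ck$ and $\int\rho=0$, and put $\theta(u)=(2u)^{-1}\int_0^u\rho$. Then $|\theta|\le C'k$, and a change of variables gives $\int_\eps^N\rho_t\,dt/t=\theta_\eps-\theta_N$. Hence
\begin{equation}\label{calderon}
\int_\eps^NT[\rho_t]\,\frac{dt}t=T[\theta_\eps]-T[\theta_N],\qquad c_\rho:=\int_0^\infty\theta=\int_0^\infty\widehat\rho(t^2)\,\frac{dt}t,
\end{equation}
where the last equality is obtained by taking Laplace transforms at $z=1$. Since $k*k\lesssim k$, this applies to the convolution of $\psi$ with finitely many dilates of $\eta$ and $\kappa$. For such $\rho$ we have $c_\rho>0$.

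The next lemma is a form of the standard quadratic estimate on Hilbert space.

\begin{lemma}\label{hilbert}
Suppose that $(T_u)$ acts as a strongly continuous semigroup on a Hilbert space $\Hi$, with $\|T_u\|\le e^{u/(2r^2)}$. If $F\in L^2((0,r),dt/t;\Hi)$ vanishes for $t$ near $0$, then
\[
\Big\|\int_0^r\Psi_tF_t\,\frac{dt}t\Big\|_\Hi^2\lesssim\int_0^r\|F_t\|_\Hi^2\,\frac{dt}t .
\]
\end{lemma}

\begin{proof}
Define $\widetilde\Psi_t$ like $\Psi_t$, using the contraction semigroup $\widetilde T_u=e^{-u/(2r^2)}T_u$. For $t\le r$,
\[
\|\Psi_t-\widetilde\Psi_t\|\le\int_0^\infty|\psi(u)|\big(e^{ut^2/(2r^2)}-1\big)\,du\lesssim t^2/r^2.
\]
By the Sz.-Nagy dilation theorem \cite[Theorem I.8.1]{SF}, $\widetilde T_u$ is the compression to $\Hi$ of a unitary group $e^{-iuB}$ on a larger Hilbert space. Thus $\widetilde\Psi_t$ is the compression of $\widehat\psi(it^2B)$. For real $\xi$ we have $\int_0^\infty|\widehat\psi(it^2\xi)|^2dt/t\le1/4$, so the spectral theorem gives $\int_0^\infty\|\widetilde\Psi_t^*h\|^2dt/t\le\|h\|^2/4$. Therefore $\int_0^r\|\Psi_t^*h\|^2dt/t\lesssim\|h\|^2$, which is the dual form of the claim.
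\end{proof}

\subsection{Hardy and BMO spaces}

A function $f$ is \emph{invariant} if $T_uf=f$ for all $u$. In that case $\M f=|f|$ and $\G f=0$. Let
\[
L^1_0=\{f\in L^1:\|P_tf\|_1\to0\text{ as }t\to\infty\}.
\]
This is the closed span of the ranges of the operators $I-T_u$, that is, the closure of the range of $L$. Indeed, $f=\lim_{t\to\infty}(I-P_t)f$ gives one inclusion, and \eqref{limits} gives the other. By \eqref{limits} again, $T[\theta_N]f\to0$ as $N\to\infty$ for $f\in L^1_0$ and $\theta\in L^1(0,\infty)$.

\begin{definition}
We set $H^1_L=\{f\in L^1_0:\M f\in L^1\}$ and $\|f\|_{H^1_L}=\|\M f\|_1$. For $b\in L^\infty$ and $1\le q<\infty$ we set
\[
\|b\|_{\BMO_q}=\sup_{t>0}\big\|P_t^*\big(|b-P_t^*b|^q\big)\big\|_\infty^{1/q},
\]
where $P_t^*$ is the transpose of $P_t$.
\end{definition}

We have $|f|\le\M f$, and $\M(\sum f_j)\le\sum\M f_j$ for every series that converges in $L^1$. It follows that $H^1_L$ is a Banach space, continuously embedded in $L^1$.

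\section{Atoms and approximate molecules on $H^1_L$}\label{s3}

\subsection{Atoms and molecules}

Since $X$ has no balls, the role of a normalized ball of radius $r$ is played by a function $P_r\nu$, where $\nu\ge0$ has mass at most one.

\begin{definition}\label{molecule}
Let $1<s\le\infty$ and $r>0$. A function $h$ \emph{has size} $(s,r)$ if
\begin{itemize}
\item[M1.] $h=vw$, where $w=P_r\nu$, $\nu\ge0$, $\|\nu\|_1\le1$ and $\|v\|_{L^s(w\,d\mu)}\le1$.
\end{itemize}
An \emph{$s$-atom} is a function $(I-P_r)h$, where $h$ has size $(s,r)$ for some $r$. An \emph{$s$-molecule} is a function $m$ which, for some $r$, has size $(s,r)$ and satisfies
\begin{itemize}
\item[M2.] $\displaystyle\int_r^\infty\|P_tm\|_1\,\frac{dt}t\le1$.
\end{itemize}
\end{definition}

Since $\|w\|_1\le1$, condition (M1) implies $\|h\|_1\le1$, and it becomes stronger as $s$ increases. Since $\|P_tm\|_1$ is nonincreasing in $t$, a molecule belongs to $L^1_0$ and satisfies
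\begin{equation}\label{dini}
\sum_{i\ge0}\|P_{2^ir}m\|_1\le1+\frac1{\log2}.
\end{equation}

\begin{example}
Take $L=I-\Delta$ on $\R^n$. Let $m$ be supported in a ball $B$ of radius $r\le1$, with $\|m\|_2\le|B|^{-1/2}$. For $\nu=|B|^{-1}\one_B$ we have $P_r\nu\gtrsim_n|B|^{-1}$ on $B$, so a fixed multiple of $m$ has size $(2,r)$. The convolution kernel $p_t$ of $P_t$ satisfies $\int p_t=e^{-t}$ and $\|\nabla p_t\|_1\lesssim_n1/t$. Hence $\|P_tm\|_1=e^{-t}|\int m|+O_n(r/t)$, and
\[
\int_r^\infty\|P_tm\|_1\,\frac{dt}t=\Big|\int m\Big|\int_r^\infty e^{-t}\,\frac{dt}t+O_n(1).
\]
Up to constants, (M2) is therefore the condition \eqref{logcond} of \cite{DafniYue,DLPV}.
\end{example}

\begin{proposition}\label{molbound}
Every $s$-molecule $m$ satisfies $\|m\|_{H^1_L}\lesssim_s1$.
\end{proposition}

\begin{proof}
We may assume that $s<\infty$. Write $m=vw$ as in (M1). By Lemma~\ref{kernels}(a), $P_tw\le e^{t/r}w$. In particular, $P_t$ preserves the subspace of functions that vanish on $\{w=0\}$. Consequently
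\[
\widetilde P_t\varphi=e^{-t/r}w^{-1}P_t(\varphi w)
\]
defines a strongly continuous semigroup of positive contractions on $L^1(w\,d\mu)$, which is also contractive on $L^\infty(w\,d\mu)$. For such a semigroup, the maximal ergodic theorem \cite[Section VIII.7]{DS} states that $v^*=\sup_{t>0}t^{-1}\int_0^t\widetilde P_\tau|v|\,d\tau$ satisfies $\|v^*\|_{L^s(w\,d\mu)}\lesssim_s\|v\|_{L^s(w\,d\mu)}$. For $t\le2r$, Lemma~\ref{kernels}(a) gives
\[
|P_tm|\le\frac4t\int_{t/2}^tP_\tau|m|\,d\tau\le4e^2\,v^*w,
\]
and $\|v^*w\|_1\lesssim_s1$ by H\"older's inequality.

If $\tau=2^ir$ with $i\ge0$, and $2\tau\le t\le4\tau$, then $|P_tm|\le P_{t-\tau}|P_\tau m|\le3P_\tau|P_\tau m|$. By \eqref{dini}, it follows that $\|\sup_{t\ge2r}|P_tm|\,\|_1\lesssim1$.
\end{proof}

\begin{proposition}\label{atommol}
Every $s$-atom is an absolute constant times an $s$-molecule. Every $s$-molecule is a sum $\sum\lambda_ia_i$ of $s$-atoms with $\sum|\lambda_i|\lesssim1$.
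\end{proposition}

\begin{proof}
Let $a=(I-P_r)h$, with $h$ as in (M1), and put $w'=\frac12P_r(\nu+|h|)$. Then $w\le2w'$ and $|P_rh|\le2w'$, so $\|a/w'\|_{L^s(w'd\mu)}\le4$. Moreover, $\|P_ta\|_1\lesssim r/t$ by Lemma~\ref{kernels}(d). This proves the first statement.

For a molecule $m$ at scale $r$, put $\tau_i=2^ir$. Telescoping gives, in $L^1$,
\[
m=(I-P_r)m+(I-P_r)P_rm+\sum_{i\ge0}(I-P_{\tau_i})P_{\tau_i}\big[(I+P_{\tau_i})P_{\tau_i}m\big].
\]
The function $P_\tau\varphi$ has size $(\infty,\tau)$ whenever $\|\varphi\|_1\le1$. The second statement now follows from \eqref{dini}.
\end{proof}

\subsection{Approximately invariant majorants}

Truncated maximal functions and truncated square functions have the following structure in common.

\begin{definition}
A \emph{majorant} is a family $(S_t)_{t>0}$ of nonnegative functions such that $\|S\|:=\sup_t\|S_t\|_1<\infty$ and
\[
S_{t+\tau}\le S_t,\qquad S_{t+\tau}\le P_\tau S_t\qquad\text{for all }t,\tau>0.
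\]
We write $\sigma(t)=\|S_t\|_1$, and $S_\infty$ for the limit of $S_t$ in $L^1$ as $t\to\infty$.
\end{definition}

Given nonnegative functions $\nu_j$, $j\in\Z$, with $\sum\|\nu_j\|_1<\infty$, we define
\begin{equation}\label{W}
W_t=\sum_{j:\,2^j\ge t}P_{2^j}\nu_j,\qquad t\ge0.
\end{equation}
The next lemma is the key step of the paper. Part (i) says that the failure of invariance of a majorant is summable over the scales. Part (ii) is our substitute for a Whitney decomposition.

\begin{lemma}\label{key}
Let $(S_t)$ be a majorant.
\begin{itemize}
\item[(i)] For $0<\tau\le t$ we have $\|S_t-P_\tau S_t\|_1\le2(\sigma(t)-\sigma(2t))$. Moreover, $\|Q_tS_t\|_1\lesssim\sigma(t)-\sigma(2t)$.
\item[(ii)] The functions $\nu_j=S_{2^j}-S_{2^{j+2}}\ge0$ satisfy $\sum\|\nu_j\|_1\le2\|S\|$, and for every $t>0$,
\[
S_{4t}\le S_\infty+W_t,\qquad P_tS_t\le2(S_\infty+W_0).
\]
\end{itemize}
\end{lemma}

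\begin{proof}
(i) Let $d=S_t-P_\tau S_t$. We have $P_\tau S_t\ge S_{t+\tau}\ge S_{2t}$, so $d_+\le S_t-S_{2t}$. Also $\int d\ge0$, because $P_\tau$ is a contraction. Hence $\|d\|_1\le2\int d_+\le2(\sigma(t)-\sigma(2t))$. The second estimate follows from the first and the identity
\[
Q_tS_t=\frac1t\int_0^tQ_t(S_t-P_\tau S_t)\,d\tau+P_t(S_t-P_tS_t).
\]

(ii) The bound on $\sum\|\nu_j\|_1$ follows by telescoping. Letting $t\to\infty$ in the definition gives $S_\infty\le P_\tau S_\infty$, and comparing integrals shows that equality holds. Thus $P_tS_t\to S_\infty$ in $L^1$ as $t\to\infty$. Since $P_tS_{2t}\ge S_{3t}\ge S_{4t}$,
\[
P_tS_t-P_{2t}S_{2t}=P_t(S_t-P_tS_{2t})\le P_t(S_t-S_{4t}).
\]
Summing over $t=2^j$, $j\ge l$, we obtain
\[
P_{2^l}S_{2^l}\le S_\infty+W_{2^l}\qquad(l\in\Z).
\]
If $t\le2^l<2t$, then $S_{4t}\le S_{2^{l+1}}\le P_{2^l}S_{2^l}$ and $W_{2^l}=W_t$. If $2^l\le t<2^{l+1}$, then $P_tS_t\le2P_{2^l}S_{2^l}$ by Lemma~\ref{kernels}(a). These two observations give the two claims.
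\end{proof}

\subsection{Construction of molecules}

For a measurable function $F$ on $X\times(0,\infty)$ and $W_t$ as in \eqref{W}, put
\[
\E(F)=\int_0^\infty\!\!\int_X\frac{|F_t|^2}{W_t}\,d\mu\,\frac{dt}t .
\]

\begin{proposition}\label{synthesis}
If $\E(F)<\infty$, then the limit
\[
\pi(F)=\lim_{\eps\to0,\ N\to\infty}\int_\eps^N\Psi_tF_t\,\frac{dt}t
\]
exists in $H^1_L$. It is a sum $\sum\lambda_im_i$ of $2$-molecules with $\sum|\lambda_i|\lesssim\big(\E(F)\sum_j\|\nu_j\|_1\big)^{1/2}$.
\end{proposition}

\begin{proof}
Suppose first that $F_t=0$ for $t$ outside a compact subinterval of $(0,\infty)$. Then $F$ is integrable, by the Cauchy--Schwarz inequality. Put
\[
F^j_t=\one_{\{t\le2^j\}}\,F_t\,\frac{P_{2^j}\nu_j}{W_t},\qquad e_j^2=\int_0^{2^j}\!\!\int_X\frac{|F^j_t|^2}{P_{2^j}\nu_j}\,d\mu\,\frac{dt}t .
\]
Then $\sum F^j=F$, $\sum|F^j|=|F|$ and $\sum e_j^2=\E(F)$. In particular, $\pi(F)=\sum\pi(F^j)$ in $L^1$.

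Fix $j$ with $\nu_j\ne0$, and let $r=2^j$ and $w=K_rP_{r/2}\nu_j$. By Lemma~\ref{kernels}(c),
\[
T_uw\le e^{u/r^2}w,\qquad P_r\nu_j\lesssim w\lesssim P_{r/2}\nu_j .
\]
Let $\Hi\subset L^1$ be the Hilbert space with norm $\|h\|_\Hi^2=\int|h|^2/w\,d\mu$. By \eqref{CS}, $|T_uh|^2/w\le e^{u/r^2}T_u(|h|^2/w)$, so $\|T_u\|_{\Hi\to\Hi}\le e^{u/(2r^2)}$. If $|h|\le w$, then
\[
\|T_uh-h\|_\Hi^2\le(1+e^{u/r^2})\|T_uh-h\|_1\to0\qquad\text{as }u\to0.
\]
Multiples of such $h$ are dense in $\Hi$, so the semigroup is strongly continuous there. Lemma~\ref{hilbert} yields
\[
\int_X\frac{|\pi(F^j)|^2}{P_{r/2}\nu_j}\,d\mu\lesssim\|\pi(F^j)\|_\Hi^2\lesssim e_j^2 .
\]
By Lemma~\ref{kernels}(d) and the Cauchy--Schwarz inequality, we also have
\[
\|P_\tau\pi(F^j)\|_1\lesssim\int_0^r\frac{t^2}{\tau^2}\,\|F^j_t\|_1\,\frac{dt}t\lesssim\frac{r^2}{\tau^2}\,e_j\|\nu_j\|_1^{1/2}.
\]
Thus $\pi(F^j)$ is $Ce_j\|\nu_j\|_1^{1/2}$ times a function satisfying (M1) and (M2) at scale $r/2$, with $s=2$ and $\nu=\nu_j/\|\nu_j\|_1$. Summing over $j$ and using the Cauchy--Schwarz inequality proves the proposition in this case.

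For general $F$, this case and Proposition~\ref{molbound} show that the truncated integrals are Cauchy in $H^1_L$. Choose compact intervals $I_1\subset I_2\subset\cdots$ exhausting $(0,\infty)$, with $\E(F\one_{\{t\notin I_n\}})\le4^{-n}\E(F)$, and let $I_0=\emptyset$. Applying the first case to each $F\one_{\{t\in I_{n+1}\setminus I_n\}}$ and summing over $n$ gives the decomposition.
\end{proof}

\section{The Fefferman--Stein theorem}\label{s4}

We can now state the main result.

\begin{theorem}\label{main}
Let $(T_u)$ be a strongly continuous semigroup of positive contractions on $L^1$, and let $1<s\le\infty$. For $f\in L^1$, the following are equivalent:
\begin{itemize}
\item[(i)] $\M f\in L^1$;
\item[(ii)] $\G f\in L^1$;
\item[(iii)] $f=f_\infty+\sum\lambda_im_i$, where $f_\infty\in L^1$ is invariant, the $m_i$ are $s$-molecules and $\sum|\lambda_i|<\infty$;
\item[(iv)] the same as \textup{(iii)}, with $s$-atoms in place of $s$-molecules.
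\end{itemize}
When these conditions hold, $P_tf\to f_\infty$ in $L^1$ as $t\to\infty$, and
\[
\|\M(f-f_\infty)\|_1\approx\|\G f\|_1\approx_s\inf\sum|\lambda_i|,
\]
where the infimum is over either kind of decomposition. In particular, $\|\M f\|_1\approx\|f\|_1+\|\G f\|_1$ for all $f\in L^1$.
\end{theorem}

The proof rests on two lemmas, each of which applies Lemma~\ref{key} to a different majorant.

\begin{lemma}\label{MtoG}
For every $f\in L^1$ we have $\|\G f\|_1\lesssim\|\M f\|_1$.
\end{lemma}

\begin{proof}
Assume that $\M f\in L^1$. Put $U_t=P_tf$ and $S_t=\sup_{\tau\ge t}|U_\tau|$. Since $|U_{t'+\tau}|\le P_\tau|U_{t'}|\le P_\tau S_t$ for $t'\ge t$, the family $(S_t)$ is a majorant with $\|S\|\le\|\M f\|_1$. By Lemma~\ref{key}(ii), the function $V=2(S_\infty+W_0)$ satisfies
\begin{equation}\label{V}
\|V\|_1\le6\|\M f\|_1,\qquad P_{t/2}S_t\le P_{t/2}S_{t/2}\le V\quad(t>0).
\end{equation}
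Define
\[
Z_t=\frac{|U_t|^2}{S_t}+S_t,\qquad \zeta(t)=\|Z_t\|_1\le2\|\M f\|_1 .
\]

Fix $t>0$. We have $|U_{2t}|\le S_{2t}\le P_tS_t$, so $v=U_{2t}/P_tS_t$ satisfies $|v|\le1$. Consider the nonnegative function
\[
D_t=\int_0^\infty\frac{|T_uU_t-v\,T_uS_t|^2}{T_uS_t}\,\eta_t(u)\,du=\int_0^\infty\frac{|T_uU_t|^2}{T_uS_t}\,\eta_t(u)\,du-\frac{|U_{2t}|^2}{P_tS_t}.
\]
By \eqref{CS}, the last integral is at most $P_t(|U_t|^2/S_t)$. Furthermore,
\[
\frac{|U_{2t}|^2}{S_{2t}}-\frac{|U_{2t}|^2}{P_tS_t}=\frac{|U_{2t}|^2}{S_{2t}\,P_tS_t}\,(P_tS_t-S_{2t})\le P_tS_t-S_{2t}.
\]
Together these give $D_t\le P_tZ_t-Z_{2t}$, and hence
\begin{equation}\label{D}
\|D_t\|_1\le\zeta(t)-\zeta(2t).
\end{equation}

Next we split $Q_{2t}f$ into a term that measures the failure of invariance of $S_t$ and a term controlled by $D_t$:
\[
\tfrac12Q_{2t}f=Q_tU_t=v\,Q_tS_t+\int_0^\infty(T_uU_t-v\,T_uS_t)\,\kappa_t(u)\,du .
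\]
By Lemma~\ref{kernels}(b) and \eqref{V}, $|Q_tS_t|\lesssim V$. For the same reasons, the square of the modulus of the last integral is at most
\[
D_t\int_0^\infty\frac{\kappa_t(u)^2}{\eta_t(u)}\,T_uS_t\,du\lesssim D_t\,P_{t/2}S_t\le D_tV .
\]
Therefore $|Q_{2t}f|^2\lesssim V\,(|Q_tS_t|+D_t)$. Lemma~\ref{key}(i) and \eqref{D} now give
\[
\int_X\frac{|Q_{2t}f|^2}V\,d\mu\lesssim\sigma(t)-\sigma(2t)+\zeta(t)-\zeta(2t).
\]
Sum this over $t=2^j\tau$, $j\in\Z$; the right side telescopes. Integrating over $\tau\in[1,2]$ against $d\tau/\tau$, we obtain $\int(\G f)^2/V\,d\mu\lesssim\|\M f\|_1$. The lemma follows from the Cauchy--Schwarz inequality and \eqref{V}.
\end{proof}

\begin{lemma}\label{GtoT}
Let $f\in L^1$ with $\G f\in L^1$, and put $F_t=Q_{8t}f$. There are $\nu_j\ge0$ such that $\sum\|\nu_j\|_1\le2\|\G f\|_1$ and $\E(F)\lesssim\|\G f\|_1$.
\end{lemma}

\begin{proof}
Define
\[
G_t=\G(P_tf)=\Big(\int_t^\infty(\tau-t)|\partial_\tau P_\tau f|^2d\tau\Big)^{1/2},\qquad H_t=\Big(\int_t^\infty|Q_\tau f|^2\,\frac{d\tau}\tau\Big)^{1/2}.
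\]
Then $G_t\le\G f$, $G_t$ decreases to $0$ almost everywhere, and $H_{2t}\le\sqrt2\,G_t$. For any $h$, the function $\G h$ is the supremum of $|\int\varphi(y)Q_yh\,dy/y|$ over a countable dense set of compactly supported $\varphi$ in the unit ball of $L^2(dy/y)$. These operators commute with $P_\tau$, so $\G(P_\tau h)\le P_\tau\G h$ whenever $\G h\in L^1$. Hence $(G_t)$ is a majorant with $G_\infty=0$.

Lemma~\ref{key}(ii) provides functions $\nu_j$ with $\sum\|\nu_j\|_1\le2\|\G f\|_1$ and $H_{8t}\le\sqrt2\,G_{4t}\le\sqrt2\,W_t$. Since $-t\partial_t(H_t^2)=|Q_tf|^2$, we have
\begin{equation}\label{ftc}
\int_0^\infty|Q_{8t}f|^2H_{8t}^{p-2}\,\frac{dt}t=\frac2p(\G f)^p,\qquad 1\le p\le2,
\end{equation}
at every point where $\G f<\infty$. The case $p=1$ gives $\E(F)\le2\sqrt2\,\|\G f\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Conditions (iii) and (iv) are equivalent, with comparable infima, by Proposition~\ref{atommol}. If (iii) holds, then Proposition~\ref{molbound} shows that $f-f_\infty\in H^1_L$, with norm $\lesssim_s\sum|\lambda_i|$. This gives (i) and $P_tf\to f_\infty$. Lemma~\ref{MtoG} shows that (i) implies (ii). Applied to $f-f_\infty$, it gives $\|\G f\|_1\lesssim\|\M(f-f_\infty)\|_1$. It remains to deduce (iii) from (ii), with $\sum|\lambda_i|\lesssim\|\G f\|_1$.

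\smallskip
\emph{The case $s=2$.} Let $F_t=Q_{8t}f$. By Lemma~\ref{GtoT} and Proposition~\ref{synthesis}, $\pi(F)$ is a sum of $2$-molecules with $\sum|\lambda_i|\lesssim\|\G f\|_1$. Apply \eqref{calderon} with $\rho=\psi*\kappa_8$, so that $T[\rho_t]=\Psi_tQ_{8t}$. As $\eps\to0$ we have $T[\theta_\eps]f\to c_\rho f$. Hence $T[\theta_N]f\to c_\rho f-\pi(F)$ in $L^1$ as $N\to\infty$, and this limit is invariant by \eqref{limits}. Thus $f=f_\infty+c_\rho^{-1}\pi(F)$ with $f_\infty$ invariant. In particular, $\|\M(f-f_\infty)\|_1\approx\|\G f\|_1$.

\smallskip
\emph{The case $s=\infty$.} Let $m=vw$ be a $2$-molecule at scale $r$, with $w=P_r\nu$. For $\Lambda\ge1$ put
\[
h=m\one_{\{|v|>\Lambda\}},\qquad m''=(I-P_r)h,\qquad m'=m-m''=(m-h)+P_rh .
\]
Since $\int_{\{|v|>\Lambda\}}|v|^{3/2}w\,d\mu\le\Lambda^{-1/2}$, the function $\Lambda^{1/3}m''$ is a $\frac32$-atom. By Propositions~\ref{molbound} and~\ref{atommol}, $\|m''\|_{H^1_L}\lesssim\Lambda^{-1/3}$. On the other hand,
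\[
|m'|\le P_r(\Lambda\nu+|h|),\qquad \|P_tm'\|_1\le\|P_tm\|_1+Cr/t,
\]
so $m'$ is $C\Lambda$ times an $\infty$-molecule.

Take $\Lambda$ to be a large absolute constant, and split in this way each molecule produced by the case $s=2$. We find that every $\varphi\in H^1_L$ can be written as $\sum\lambda_im_i'+\varphi_1$, where the $m_i'$ are $\infty$-molecules, $\sum|\lambda_i|\lesssim\|\varphi\|_{H^1_L}$ and $\|\varphi_1\|_{H^1_L}\le\frac12\|\varphi\|_{H^1_L}$. Iterating, starting from $\varphi=f-f_\infty$, proves (iii) for $s=\infty$. The case of general $s$ follows, because an $\infty$-molecule is an $s$-molecule.

Finally, $|f|\le\M f$ and $\|f_\infty\|_1\le\|f\|_1$, which gives the last assertion of the theorem.
\end{proof}

\section{Duality and boundedness of operators}\label{s5}

\subsection{Duality with BMO}

In this generality, BMO has to be understood as a weak-star completion of $L^\infty$. The following theorem identifies that completion with the dual of $H^1_L$.

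\begin{theorem}\label{duality}
Let $1\le q<\infty$.
\begin{itemize}
\item[(i)] For $b\in L^\infty$, the norm of the functional $f\mapsto\int fb\,d\mu$ on $H^1_L$ is comparable to $\|b\|_{\BMO_q}$, with constants depending only on $q$. In particular, the John--Nirenberg equivalence $\|b\|_{\BMO_q}\approx_q\|b\|_{\BMO_1}$ holds.
\item[(ii)] For each $\ell\in(H^1_L)^*$ there are $b_n\in L^\infty$ with $\|b_n\|_{\BMO_1}\lesssim\|\ell\|$ such that $\ell(f)=\lim\int fb_n\,d\mu$ for all $f\in H^1_L$.
\item[(iii)] For all $f\in L^1_0$,
\[
\|\M f\|_1\approx\sup\Big\{\Big|\int fb\,d\mu\Big|:b\in L^\infty,\ \|b\|_{\BMO_1}\le1\Big\}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $1/s+1/q=1$. For an $s$-atom $a=(I-P_r)(vP_r\nu)$ we have
\[
\int ab\,d\mu=\int v\,(b-P_r^*b)\,P_r\nu\,d\mu.
\]
Take the supremum of the modulus over $v$, then over $\nu$, then over $r$. This shows that $\|b\|_{\BMO_q}$ equals the supremum of $|\int ab\,d\mu|$ over all $s$-atoms. The claim follows from Theorem~\ref{main}.

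(ii) Let
\[
\Pi_n=P_{2^{-n}}-P_{2^n}=\sum_{-n\le j<n}(I-P_{2^j})P_{2^j}.
\]
Each summand maps the unit ball of $L^1$ to $\infty$-atoms. Hence $\Pi_n:L^1\to H^1_L$ is bounded, and $\ell\circ\Pi_n$ is represented by some $b_n\in L^\infty$. Since $\M(P_tf)\le\M f$, the norm of $\Pi_n$ on $H^1_L$ is at most $2$. By (i), $\|b_n\|_{\BMO_1}\lesssim\|\ell\|$.

Now $\G f(x)$ is the norm of $t\mapsto\partial_tP_tf(x)$ in $L^2(t\,dt)$, and $P_\tau$ acts on this function by left translation. These translations are contractions of $L^2(t\,dt)$. They tend strongly to $I$ as $\tau\to0$ and to $0$ as $\tau\to\infty$. For $f\in H^1_L$, dominated convergence therefore gives $\|\G(f-\Pi_nf)\|_1\to0$. By Theorem~\ref{main}, $\Pi_nf\to f$ in $H^1_L$.

(iii) One inequality follows from (i). Let $A$ be the supremum. If $\|\ell\|\le1$, then $|\ell(\Pi_nf)|=|\int fb_n\,d\mu|\lesssim A$, so $\|\M(\Pi_nf)\|_1\lesssim A$. Since $\Pi_nf\to f$ in $L^1$, we get $\|\max_{t\in J}|P_tf|\,\|_1\lesssim A$ for every finite set $J$. Monotone convergence completes the proof.
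\end{proof}

\subsection{Holomorphic multipliers}

Fix $\pi/2<\omega<\pi$, and let $\Sigma_\omega=\{z\ne0:|\arg z|<\omega\}$. On $L^1_0$, the operator $L$ is injective, has dense range, and is sectorial of angle at most $\pi/2$. Each $\phi\in H^\infty(\Sigma_\omega)$ therefore defines a closed operator $\phi(L)$ on $L^1_0$. This calculus obeys the product rule and is consistent with $\widehat\rho(L)=T[\rho]$; see \cite[Chapters 2 and 3]{Haase}. The imaginary powers of $L$ are examples.

\begin{theorem}\label{multipliers}
If $f\in H^1_L$ and $\phi\in H^\infty(\Sigma_\omega)$, then $f$ is in the domain of $\phi(L)$ and
\[
\|\phi(L)f\|_{H^1_L}\lesssim_\omega\|\phi\|_\infty\|f\|_{H^1_L}.
\]
Conversely, suppose that $f\in L^1_0$ and $\|\phi(L)f\|_1\le A\|\phi\|_\infty$ for all $\phi\in H^\infty(\Sigma_\omega)$. Then $\|f\|_{H^1_L}\lesssim_\omega A$.
\end{theorem}

\begin{proof}
Let $\|\phi\|_\infty\le1$. Let $\Gamma$ be the boundary of a sector with angle halfway between $\pi/2$ and $\omega$, oriented upward. By Cauchy's formula, $\phi(z)\widehat\kappa(t^2z)$ is the Laplace transform of
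\[
\beta^t(u)=\frac1{2\pi i}\int_\Gamma e^{uz}\phi(z)\,t\sqrt z\,e^{-t\sqrt z}\,dz .
\]
With $c=c(\omega)>0$, we have
\[
|\beta^t(u)|\lesssim\int_0^\infty e^{-cuy-ct\sqrt y}\,t\sqrt y\,dy\lesssim_\omega\min(tu^{-3/2},t^{-2})\approx k_t(u).
\]
By Lemma~\ref{kernels}(c), the operator $\Phi_t=\phi(L)Q_tP_t=T[\beta^t]P_t$ satisfies $|\Phi_th|\lesssim_\omega P_t|h|$.

Take $F$ and $\nu_j$ from Lemma~\ref{GtoT}, and put $\widetilde F_t=\Phi_tF_t$. Lemma~\ref{kernels}(a) gives $P_tW_t\le2W_t$. By \eqref{CS},
\[
|\widetilde F_t|^2/W_t\lesssim_\omega P_t\big(|F_t|^2/W_t\big),
\]
so $\E(\widetilde F)\lesssim_\omega\E(F)$. Now apply \eqref{calderon} with $\rho=\psi*\kappa*\eta*\kappa_8$. The functions $f_{\eps,N}=\int_\eps^N\Psi_tQ_tP_tF_t\,dt/t$ converge to $c_\rho f$ in $L^1$. By Proposition~\ref{synthesis}, $\phi(L)f_{\eps,N}=\int_\eps^N\Psi_t\widetilde F_t\,dt/t$ converges to $\pi(\widetilde F)$. Since $\phi(L)$ is closed, $\phi(L)f=c_\rho^{-1}\pi(\widetilde F)$. The norm of this function in $H^1_L$ is $\lesssim_\omega\|\G f\|_1\lesssim\|f\|_{H^1_L}$.

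For the converse, let $Y(\tau)=(Q_{2^j\tau}f)_{|j|\le J}$ for $1\le\tau\le2$. For any choice of signs, the function $\sum_{|j|\le J}\pm\widehat\kappa(4^j\tau^2z)$ and its derivative in $\tau$ are bounded on $\Sigma_\omega$ by a constant depending only on $\omega$. Khintchine's inequality gives
\[
\int_X\big(|Y(\tau)|+|Y'(\tau)|\big)\,d\mu\lesssim_\omega A,
\]
where $|\cdot|$ is the Euclidean norm. Since
\[
\Big(\int_{2^{-J}}^{2^{J+1}}|Q_tf|^2\,\frac{dt}t\Big)^{1/2}\le\sup_{1\le\tau\le2}|Y(\tau)|\le|Y(1)|+\int_1^2|Y'(\tau)|\,d\tau,
\]
letting $J\to\infty$ yields $\|\G f\|_1\lesssim_\omega A$. Theorem~\ref{main} applies with $f_\infty=0$.
\end{proof}

\subsection{Interpolation and the reverse Littlewood--Paley--Stein inequality}

In this subsection we assume in addition that $\|T_uf\|_\infty\le\|f\|_\infty$ for $f\in L^1\cap L^\infty$. Then $(T_u)$ is a strongly continuous contraction semigroup on $L^p$ for $1\le p<\infty$. For $1<p<\infty$, the mean ergodic theorem says that $L^p$ is the direct sum of the invariant functions and the closed span of the ranges of the operators $I-T_u$. By \eqref{limits}, which also holds on $L^p$, the limit $f_\infty=\lim P_tf$ exists in $L^p$. More generally, $T[\theta_N]f\to(\int\theta)f_\infty$ for $\theta\in L^1(0,\infty)$.

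\begin{theorem}\label{interpolation}
Let $1\le p\le2$, and let $f\in L^p$ with $\G f\in L^p$. Then
\[
\|f-f_\infty\|_p\le C\|\G f\|_p
\]
with an absolute constant $C$. Moreover, let $R$ be a linear contraction on $L^2$ such that $\|Rh\|_1\le\|h\|_{H^1_L}$ for all $h\in H^1_L\cap L^2$. If also $f\in L^2$, then $\|R(f-f_\infty)\|_p\le C\|\G f\|_p$.
\end{theorem}

Combined with the known bound $\|\G f\|_p\lesssim_p\|f\|_p$ for $1<p<\infty$ \cite{Stein,Xu}, the second statement shows that $H^1_L$ serves as an endpoint for interpolation with $L^2$.

\begin{proof}
The case $p=1$ follows from Theorem~\ref{main}. Let $p>1$, and normalize so that $\|\G f\|_p=1$. For the first statement take $R=I$.

Define $G_t$ and $H_t$ as in the proof of Lemma~\ref{GtoT}. By Jensen's inequality, $G_{t+\tau}^p\le(P_\tau G_t)^p\le P_\tau(G_t^p)$. Thus $(G_t^p)$ is a majorant which tends to $0$. Lemma~\ref{key}(ii) gives functions $\nu_j$ with $\sum\|\nu_j\|_1\le2$ and $H_{8t}^p\le2W_t$. For $0<\eps<N$ and $\delta>0$, the set
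\[
\Omega=\big\{(x,t):\ \eps\le t\le N,\ \ \delta\le H_{8t}(x)\le1/\delta,\ \ |Q_{8t}f(x)|\le1/\delta\big\}
\]
has finite measure. Put
\[
F^z_t=\one_\Omega\,(Q_{8t}f)\,H_{8t}^{\,p(1-z/2)-1}.
\]
The map $z\mapsto F^z$ is entire with values in $L^\infty(\Omega)$, and it is bounded on the strip $0\le\operatorname{Re}z\le1$. Since $W_t\ge\delta^p/2$ on $\Omega$, the operator $\pi$ maps $L^\infty(\Omega)$ boundedly into $H^1_L\cap L^2$.

If $\operatorname{Re}z=0$, then $\E(F^z)\lesssim1$ by \eqref{ftc}. Propositions~\ref{synthesis} and~\ref{molbound} give $\|R\pi(F^z)\|_1\lesssim1$. If $\operatorname{Re}z=1$, then $\int_0^\infty\|F_t^z\|_2^2\,dt/t\lesssim1$, again by \eqref{ftc}. Lemma~\ref{hilbert}, with $\Hi=L^2$ and $r=N$, gives $\|R\pi(F^z)\|_2\lesssim1$. The three lines theorem at $z=2-2/p$ now yields
\[
\big\|R\,\pi(\one_\Omega Q_{8t}f)\big\|_p\lesssim1 .
\]
Let $\delta\to0$, and then let $\eps\to0$ and $N\to\infty$. By \eqref{calderon} with $\rho=\psi*\kappa_8$, the functions $\pi(\one_\Omega Q_{8t}f)$ converge to $c_\rho(f-f_\infty)$ in $L^p$, and also in $L^2$ when $f\in L^2$. Both statements follow from Fatou's lemma.
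\end{proof}

\subsection{The heat maximal function}

We return to a general semigroup and put $\M_Tf=\sup|T_uf|$, where $u$ runs over the positive rationals. By subordination, $\M f\le\M_Tf$. The reverse inequality for the $L^1$ norms fails on Damek--Ricci spaces \cite{MMVV}. It does hold whenever the semigroup is bounded analytic on $L^1$.

\begin{theorem}
Suppose that $\|uLT_u\|_{L^1\to L^1}\le\Lambda$ for all $u>0$. Then $\|\M_Tf\|_1\approx_\Lambda\|\M f\|_1$ for all $f\in L^1$.
\end{theorem}

\begin{proof}
By Theorem~\ref{main}, it is enough to show that $\|\M_Ta\|_1\lesssim_\Lambda1$ for an $\infty$-atom $a=(I-P_r)h$, where $|h|\le P_r\nu$. We have $|a|\le P_r(\nu+|h|)$. By Lemma~\ref{kernels}(c), $|T_ua|\lesssim K_r(\nu+|h|)$ for $u\le r^2$, and the right side has $L^1$ norm $\lesssim1$.

For $u\ge r^2$ we use $|T_ua|\le|T_{r^2}a|+\int_{r^2}^\infty|LT_ya|\,dy$. The hypothesis gives
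\[
\|T_y(I-P_r)\|\le\int_0^\infty\eta_r(u)\min(2,\Lambda u/y)\,du\lesssim_\Lambda r\,y^{-1/2}.
\]
Writing $LT_y=(LT_{y/2})T_{y/2}$, we get $\|LT_ya\|_1\lesssim_\Lambda r\,y^{-3/2}$. The integral of this bound over $y\ge r^2$ is $\lesssim_\Lambda1$, which completes the proof.
\end{proof}

\end{document}
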